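\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{paralist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\T{{\mathfrak{T}_g}}
\def\Mod{{\mathrm{Mod}_g}}
\def\Vol{\mathrm{Vol}}
\def\sys{\mathrm{sys}}

\begin{document}

\title{Renormalized volume and the number of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 Mathematics Subject Classification 57K32, 30F40, 32G15, 58J52.}


\begin{abstract}
We prove that the number of closed hyperbolic 3-manifolds with volume at
most $V$, rank at most $k$ and systole at least $R$ grows in $V$ with
exponential rate at most $\frac{13}{3\pi}+O(e^{-R/5})$. This bound does not
depend on $k$. The proof uses the holomorphic factorization of the
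determinant of the Laplacian on quadratic differentials, which expresses
the Jacobian of the Bers embedding through the renormalized volume and a
product of Zograf type. It follows that the sum of the classical weights of
three-dimensional gravity over these manifolds converges for every central
charge $c>26$, once $R$ is large in terms of $c$ alone.
\end{abstract}

\maketitle

\section{Introduction}

For a hyperbolic 3-manifold $M$, let $\sys(M)$ be the infimum of the lengths
of its non-contractible loops, and let the rank of $M$ be the least number of
generators of $\pi_1(M)$. Let $\mathcal{M}(k,R)$ be the set of isometry
classes of closed orientable hyperbolic 3-manifolds with rank at most $k$ and
systole at least $R$. We study the growth rate
\[
h(k,R)=\limsup_{V\to\infty}\frac1V
\log\#\{M\in\mathcal{M}(k,R)\ |\ \Vol(M)\le V\}.
\]
Both restrictions are needed. Without the bound on the systole, Dehn filling
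gives infinitely many manifolds of bounded volume. Without the bound on the
rank, the covering construction of Burger, Gelander, Lubotzky and Mozes
\cite{BGLM} gives $V^{cV}$ manifolds.

Biringer and Souto \cite{BS} showed that a manifold in $\mathcal{M}(k,R)$
consists of boundedly many bounded pieces, joined by product regions.
Their theorem implies that $h(k,R)<\infty$, with a bound that depends on $k$
through compactness arguments. In view of the count $V^{cV}$, one might
expect $h(k,R)$ to tend to infinity with $k$. Our main theorem says that it
does not.

\begin{theorem}\label{t:main}
There is a function $\eta:(0,\infty)\to(0,\infty)$, with
$\eta(R)=O(e^{-R/5})$ as $R\to\infty$, such that
\[
h(k,R)\le \frac{13}{3\pi}+\eta(R)
\]
for every $k$ and every $R>0$.
\end{theorem}

The constant comes from the Riemann surfaces which sweep out the manifold.
McIntyre and Park \cite{MP} expressed the Bergman tau function of a surface
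through the renormalized volume and the Chern-Simons invariant of a bounding
3-manifold, together with Zograf's product over its closed geodesics. For
quadratic differentials, factorizations of the same shape are due to
McIntyre and Takhtajan \cite{MTa} for Schottky groups, and to McIntyre and
Teo \cite{MTe} for quasi-Fuchsian groups. In these the renormalized volume
is multiplied by Mumford's exponent $13$. We use such a formula to pass
information from the surface to the 3-manifold.

Let $\T$ be the Teichm\"uller space and $\Mod$ the mapping class group of
genus $g\ge2$. For $X,Y\in\T$, let $Q(X,Y)$ be the corresponding
quasi-Fuchsian manifold and $W(X,Y)$ its renormalized volume. Put
\begin{equation}\label{e:def-E}
F(X,Y)=\prod_{\{\gamma\}}\prod_{m=2}^\infty(1-q_\gamma^m),
\qquad
E(X,Y)=\frac{13}{3\pi}W(X,Y)+2\log|F(X,Y)|.
\end{equation}
Here $\{\gamma\}$ runs over the primitive conjugacy classes in the
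quasi-Fuchsian group, and $q_\gamma$ is the multiplier, of modulus
$e^{-\mathrm{length}(\gamma)}$. The following statement requires no
hypothesis on the systole.

\begin{theorem}\label{t:sum}
For every compact set $B\subset\T$,
\[
\sum_{\psi\in\Mod}\ \sup_{X,Y\in B}e^{-E(X,\psi Y)}<\infty .
\]
\end{theorem}

The reason is that $e^{-E}$ is, up to a factor invariant under $\Mod$, the
Jacobian of the Bers embedding, which is injective and has bounded image.
Thus Theorem \ref{t:sum} is a short deduction from \cite{MTe}. To obtain
Theorem \ref{t:main}, we bound $\log|F|$ by a small multiple of the volume,
with a multiple independent of the genus, and we compare product regions
with quasi-Fuchsian manifolds with asymptotically no loss of volume.

A manifold of Heegaard genus $g$ has rank at most $g$, and a surface bundle
over the circle with fiber of genus $g$ has rank at most $2g+1$. Hence we have

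\begin{corollary}
Fix $g$ and $R$. The number of closed orientable hyperbolic 3-manifolds with
systole at least $R$ and volume at most $V$ which have Heegaard genus $g$,
or which fiber with fiber of genus $g$, is at most
$\exp\big((\frac{13}{3\pi}+\eta(R)+o(1))V\big)$ as $V\to\infty$.
\end{corollary}

In three-dimensional gravity with central charge $c$, the classical weight
of a closed hyperbolic manifold is $\exp(-\frac{c}{6\pi}\Vol)$. In this
normalization our constant is the critical dimension of the bosonic string,
and Theorem \ref{t:main} gives at once

\begin{corollary}
For every $c>26$ there is $R$ such that, for every $k$,
\[
\sum_{M\in\mathcal{M}(k,R)}\exp\Big(-\frac{c}{6\pi}\Vol(M)\Big)<\infty .
\]
\end{corollary}

Bounding an entropy by a Jacobian is a standard method in smooth dynamics;
see Bowen and Ruelle \cite{BR}. The number $\frac{13}{6\pi}$ also occurs as
the coefficient of the volume in formulas for the adjoint torsion of a
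hyperbolic 3-manifold; see M\"uller \cite{Mu} and Park \cite{Pa}. Volumes of
mapping tori and of quasi-Fuchsian manifolds have been compared by Kojima
and McShane \cite{KM}, Brock and Bromberg \cite{BB}, and Viaggi \cite{Vi}.
Lemma \ref{l:deep} is a variant of these comparisons.

Theorem \ref{t:main} is only an upper bound. We prove no matching lower
bound, and we do not claim that $\frac{13}{3\pi}$ is optimal. The
subexponential factor depends on $k$ and $R$ and is not effective, so the
theorem does not cover ranks growing at a prescribed rate with the volume.

Section \ref{s:background} states the known results that we use. Theorem
\ref{t:sum} is proved in Section \ref{s:sum}. We estimate $F$ in Section
\ref{s:product} and $E$ in Section \ref{s:comparison}, and we carry out the
count in Section \ref{s:proof}.

\section{Preliminary background}\label{s:background}

Let $S$ be a closed oriented surface of genus $g\ge2$.

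\subsection{Renormalized volume and the Bers embedding}

Write $Q(X,Y)=\Gamma\backslash H^3$. The domain of discontinuity of $\Gamma$
has components $\Omega_-$ and $\Omega_+$, whose quotients are the mirror
image $\bar X$ of $X$ and the surface $Y$. We normalize $W$ to vanish when
$X=Y$. By \cite{Sch}, $W(X,Y)$ differs from the volume of the convex core by
at most a constant depending on $g$. The product $F$ converges absolutely
and is holomorphic in $\Gamma$; see \cite{MTe}. The manifolds $Q(X,Y)$ and
$Q(Y,X)$ are mirror images. Hence $E$ is continuous, symmetric, and
invariant under the diagonal action of $\Mod$.

Let $\beta_X(Y)$ be the holomorphic quadratic differential on $\bar X$ given
by the Schwarzian derivative of the Riemann map of $\Omega_-$. The following
facts are classical; see \cite{Be}, \cite{McM}. The map
$(X,Y)\mapsto(X,\beta_X(Y))$ is a holomorphic injection of
$\overline{\T}\times\T$ into the bundle of quadratic differentials over
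$\overline{\T}$. The hyperbolic supremum norm of $\beta_X(Y)$ is at most
$\frac32$. Let $\rho|dw|^2$ be the hyperbolic metric of $\Omega_+$, and let
$\phi$ be a holomorphic quadratic differential on $Y$. Then the differential
of $\beta_X$ at $Y$ sends the harmonic Beltrami differential
$\rho^{-1}\bar\phi$ to $-\frac12\mathcal{K}\bar\phi$, where
\begin{equation}\label{e:bers}
(\mathcal{K}\bar\phi)(z)=\frac{12}{\pi}\int_{\Omega_+}
\frac{\overline{\phi(w)}\,\rho(w)^{-1}}{(z-w)^4}\,d^2w,
\qquad z\in\Omega_- .
\end{equation}

\begin{theorem}[McIntyre and Teo]\label{t:MT}
Let $Z_X$ be the Selberg zeta function of $X$. With adjoints taken for the
Petersson inner products, there is $c_g>0$ such that
\[
\det(\mathcal{K}\mathcal{K}^*)=c_g\,Z_X(2)Z_Y(2)\,e^{-E(X,Y)} .
\]
\end{theorem}

This is the case $n=2$ of the main theorem of \cite{MTe}. There
$\det(\mathcal{K}\mathcal{K}^*)$ is the product of the Gram determinants of
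two Bers dual bases, and the formula contains
$\exp(\frac{13}{12\pi}S_{\mathrm{cl}})$, where $S_{\mathrm{cl}}$ is the
classical Liouville action. By \cite{TT} and \cite{KS},
$S_{\mathrm{cl}}+4W$ depends only on $g$.

\subsection{Thick Teichm\"uller geodesics}

A unit speed Teichm\"uller geodesic $c:I\to\T$ is \emph{$\epsilon$-thick} if
every $c(t)$ has hyperbolic systole at least $\epsilon$. Its \emph{model} is
$S\times I$ with the singular metric $e^{2t}dx^2+e^{-2t}dy^2+dt^2$, where
$x,y$ are the natural coordinates of the unit area quadratic differential of
$c$. If $I=[a,b]$, put $N_c=Q(c(a),c(b))$. If $I=\mathbb{R}$ and $c$ is
thick, let $N_c$ be the doubly degenerate manifold whose ending laminations
are given by the two ends of $c$.

The following theorem is due to Minsky \cite{Mi1}, \cite{Mi2}, \cite{Mi3};
see also \cite{Ra} and \cite{BCM}.

\begin{theorem}\label{t:model}
\begin{compactenum}[i)]
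\item For every $\epsilon>0$ there is $K_0=K_0(g,\epsilon)$ with the
following property. Let $c$ be $\epsilon$-thick, with $I=\mathbb{R}$, or with
$I=[a,b]$ and $b-a\ge1$. Then $\sys(N_c)\ge1/K_0$, and there is a
$\pi_1(S)$-equivariant $K_0$-quasi-isometry from the universal cover of the
model to the convex hull of the limit set of $N_c$.
\item For every $R>0$ there is $\epsilon=\epsilon(g,R)$ such that every
marked doubly degenerate manifold homeomorphic to $S\times\mathbb{R}$, with
systole at least $R$, is isometric to $N_c$ for an $\epsilon$-thick line $c$,
compatibly with the markings.
\end{compactenum}
\end{theorem}

We also use Sullivan's rigidity theorem \cite{Su}: a quasiconformal
conjugacy between finitely generated Kleinian groups whose limit set is the
whole sphere is induced by an isometry of $H^3$.

\subsection{Product regions}

We use the decomposition theorem of \cite{BS}, together with the description
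given there of the geometric limits of product regions.

\begin{theorem}[Biringer and Souto]\label{t:BS}
For every $k$ and $R$ there are $n$, $g_0$ and $b_0$ such that each
$M\in\mathcal{M}(k,R)$ contains at most $n$ submanifolds with disjoint
interiors, called product regions, with the following properties.
\begin{compactenum}[i)]
\item Each product region is homeomorphic to $S\times[0,1]$, where $S$ has
genus between $2$ and $g_0$.
\item Each component of the complement of their interiors has diameter at
most $b_0$.
\item Let $U_i\subset M_i$ be product regions of genus $g$, and let
$p_i\in U_i$ satisfy $d(p_i,\partial U_i)\to\infty$. Then a subsequence of
$(M_i,p_i)$ converges geometrically to a doubly degenerate manifold
homeomorphic to $S\times\mathbb{R}$. For large $i$, the approximating maps
restrict to homotopy equivalences $S\times\{0\}\to U_i$.
\end{compactenum}
\end{theorem}

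By Waldhausen \cite{Wa}, an embedding of $S$ in $S\times\mathbb{R}$ which is
a homotopy equivalence separates the two ends, and two disjoint such surfaces
bound a product.

\section{Summation over the mapping class group}\label{s:sum}

\begin{proof}[Proof of Theorem \ref{t:sum}]
Cover $B\times B\subset\overline{\T}\times\T$ by finitely many coordinate
polydiscs $D'$. We take each to be relatively compact in a larger polydisc
$D$ whose closure lies in a product chart, and we trivialize the bundle of
quadratic differentials holomorphically over the first factor of that chart.
It is enough to treat one pair $D'\subset D$.

For $\psi\in\Mod$ define
\[
\beta^\psi:D\to\mathbb{C}^{6g-6},\qquad
\beta^\psi(X,Y)=(X,\beta_X(\psi Y)).
\]
This map is holomorphic and injective. Let $J_\psi$ be its complex Jacobian.
The differential is block triangular, and $\psi$ is an isometry of the
Weil-Petersson metric. By \eqref{e:bers}, $|J_\psi(X,Y)|^2$ therefore equals
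$\det(\mathcal{K}\mathcal{K}^*)$ at $(X,\psi Y)$, times a positive continuous
function on $\overline D$ which does not depend on $\psi$. Since
$Z_{\psi Y}=Z_Y$, Theorem \ref{t:MT} gives
\[
e^{-E(X,\psi Y)}\le C|J_\psi(X,Y)|^2\qquad\text{on }D,
\]
with $C$ independent of $\psi$. As $J_\psi$ is holomorphic, the mean value
inequality yields
\[
\sup_{D'}e^{-E(X,\psi Y)}\le C'\int_D|J_\psi|^2=C'\,\big|\beta^\psi(D)\big|,
\]
where the last term is Lebesgue measure.

By the bound $\frac32$, all the sets $\beta^\psi(D)$ lie in one bounded set.
Let $B'$ be the projection of $\overline D$ to the second factor. If
$\beta^\psi(D)$ meets $\beta^{\psi'}(D)$, then $\psi B'$ meets $\psi'B'$,
because $\beta_X$ is injective. The action of $\Mod$ is properly
discontinuous, so the sets $\beta^\psi(D)$ have bounded multiplicity. The sum
of their measures is therefore finite.
\end{proof}

\section{Estimate of the product $F$}\label{s:product}

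The constants in this section do not depend on the topology of the manifold.
For a complete hyperbolic 3-manifold $N=\Gamma\backslash H^3$, and a point
$x\in N$ with lift $\tilde x$, put $d_\gamma=d(\tilde x,\gamma\tilde x)$ and
\[
G_N(x)=\sum_{\gamma\in\Gamma\setminus\{1\}}f(d_\gamma),
\qquad f(d)=e^{-2d}\Big(\frac1d+\frac1{d^4}\Big).
\]

\begin{lemma}\label{l:unfold}
Let $Q$ be quasi-Fuchsian, and let $Q^1$ be the closed $1$-neighborhood of
its convex core. There is an absolute constant $A$ such that
\[
\log|F|\le A\int_{Q^1}G_Q .
\]
\end{lemma}

\begin{proof}
A primitive class $\{\gamma\}$ of length $\ell$ contributes at most
$\sum_{m\ge2}e^{-m\ell}=e^{-2\ell}/(1-e^{-\ell})$ to $\log|F|$. By unfolding,
its contribution to the integral is the integral of $f(d(y,\gamma y))$ over
the preimage of $Q^1$ in $\langle\gamma\rangle\backslash H^3$. This preimage
contains the tube of radius $r=\min(\ell,1)$ about the closed geodesic. The
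tube has volume at least $\pi\ell r^2$, and $d(y,\gamma y)\le\ell+2r$ on it.
Since $f$ is decreasing, the contribution is at least
$\pi\ell r^2f(\ell+2r)$. This is at least a constant times $e^{-2\ell}$ if
$\ell\ge1$, and at least a constant times $1/\ell$ if $\ell<1$. In both cases
it is at least a constant times $e^{-2\ell}/(1-e^{-\ell})$.
\end{proof}

A packing argument bounds the number of $\gamma$ with $d_\gamma\le r$ by a
multiple of $e^{2r}$, which just fails to make $G_N$ converge. For
non-compact $N$ we gain the missing factor from the decay of the heat kernel.
This decay is due to Chavel and Feldman \cite{CF}. We include a proof of the
form we need, in order to control the constants.

\begin{lemma}\label{l:heat}
There are constants $C(R)$ and $\eta_0(R)$, with $\eta_0(R)=O(e^{-R/5})$ as
$R\to\infty$, such that the following holds. If $N$ is complete and
non-compact, $\sys(N)\ge R$, $x\in N$ and $T\ge4$, then
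\[
\sum_{d_\gamma\ge T}f(d_\gamma)\le C(R)\,T^{-1/2},
\qquad G_N(x)\le\eta_0(R).
\]
\end{lemma}

\begin{proof}
Put $r=\frac18\min(R,1)$. The constants in this proof depend only on $r$, so
they are absolute for $R\ge1$. Let $\chi$ be the characteristic function of
$B(x,r)$ divided by the volume of this ball, and put
\[
P(t)=\langle e^{-t\Delta}\chi,\chi\rangle .
\]
This is a decreasing function of $t$.

Since $N$ is not compact, there is a minimizing ray from $x$. Let $x_j$ be
its point at distance $jr$ from $x$. The balls $B(x_j,2r)$ are isometric to
balls of $H^3$ and have multiplicity at most $5$. For a real function $u$ in
the Sobolev space $H^1(N)$, let $a_j$ be its mean over $B(x_j,r)$. The
Cauchy-Schwarz and Poincar\'e inequalities give
\[
\sum_ja_j^2\le C\|u\|^2,\qquad \sum_j(a_{j+1}-a_j)^2\le C\|\nabla u\|^2 .
\]
Hence $a_0^2\le\sum_j|a_j^2-a_{j+1}^2|\le C\|u\|\,\|\nabla u\|$. Take
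$u=e^{-t\Delta}\chi$. Then $a_0=P(t)$ and $\|u\|^2=P(2t)\le P(t)$. Also
$\|\nabla u\|^2\le P(t)/t$, because $\lambda e^{-t\lambda}\le1/t$ for
$\lambda\ge0$. It follows that
\begin{equation}\label{e:decay}
P(t)\le Ct^{-1/2}.
\end{equation}

The heat kernel of $H^3$ at distance $d$ is
\begin{equation}\label{e:kernel}
p_t(d)=(4\pi t)^{-3/2}\,\frac{d\,e^{-d}}{\sinh d}\,
\exp\Big(-\frac{(d-2t)^2}{4t}\Big),
\end{equation}
and $P(t)$ is the mean of $\sum_\gamma p_t(d(y,\gamma z))$ over
$y,z\in B(\tilde x,r)$. For such $y,z$ we have
$|d(y,\gamma z)-d_\gamma|\le\frac14$. Suppose that $d\ge4$,
$|d'-d|\le\frac14$ and $\frac d2\le t\le\frac d2+\sqrt d$. Then
\eqref{e:kernel} gives $p_t(d')\ge C^{-1}d^{-1/2}e^{-2d}$. Integrating
against $dt/t$ and summing over $\gamma$, we obtain
\begin{equation}\label{e:tail}
\sum_{d_\gamma\ge T}f(d_\gamma)\le C\int_{T/2}^\infty P(t)\,\frac{dt}{t}.
\end{equation}
Together with \eqref{e:decay} this proves the first inequality. The number of
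$\gamma$ with $d_\gamma<4$ is bounded in terms of $r$, and each nontrivial one
contributes at most $f(R)$. So $G_N$ is bounded in terms of $R$.

Now let $R\ge4$. For $d'\ge R-\frac14$ we have
\[
\frac{(d'-R/2)^2}{R}-\frac{d'}4=\frac{(d'-R)(d'-R/4)}{R}\ge-1,
\]
so $p_{R/4}(d')\le Cd'e^{-2d'}e^{-d'/4}$. At most $Ce^{2j}$ elements $\gamma$
satisfy $j\le d_\gamma<j+1$, and the identity contributes at most
$Ce^{-R/4}$ to $P(R/4)$. Therefore $P(t)\le P(R/4)\le CRe^{-R/4}$ for all
$t\ge R/4$. In \eqref{e:tail} with $T=R$, we use this bound for
$t\le e^{R/2}$ and \eqref{e:decay} for $t\ge e^{R/2}$. This gives
$G_N(x)\le CR^2e^{-R/4}$.
\end{proof}

We define the function of Theorem \ref{t:main} by $\eta(R)=2A\eta_0(R)$.

\section{Comparison with doubly degenerate manifolds}\label{s:comparison}

Fix $g$ and $R$, and take $\epsilon$ and $K_0$ from Theorem \ref{t:model}.
The constants in this section may depend on $g$ and $R$. We call a
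Teichm\"uller line $c$ \emph{admissible} if it is $\epsilon$-thick and
$\sys(N_c)\ge R$.

The slices $S\times\{t\}$ of the model have bounded diameter. So the
coordinate $t$, composed with a coarse inverse of the map in Theorem
\ref{t:model}, gives a measurable uniform quasi-isometry
$\pi_c:N_c\to\mathbb{R}$. For $Q=Q(c(a),c(b))$ with $b-a\ge1$, we obtain in
the same way $\pi_Q:Q^1\to[a,b]$. For $s\le t$ put
\[
v_c(s,t)=\Vol\big(\pi_c^{-1}[s,t)\big).
\]
Covering and packing by balls give
\begin{equation}\label{e:linear}
C^{-1}(t-s)-C\le v_c(s,t)\le C(t-s)+C .
\end{equation}
The upper bound also holds for the volume of $\pi_Q^{-1}[s,t]$.

We will use one property of the model. A loop of length at most $r$, based in
$S\times\{t\}$, projects to a loop in that slice of length at most $re^{r}$.
On an $\epsilon$-thick surface, the universal covers with a unit area flat
metric and with the hyperbolic metric are uniformly quasi-isometric. Hence
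\begin{equation}\label{e:proper}
\parbox{0.82\textwidth}{at a point over $t$, a set of elements of $\pi_1(S)$
has bounded displacement in $H^3$ if and only if it has bounded displacement
at the corresponding point of the universal cover of $c(t)$.}
\end{equation}
This holds for both $N_c$ and $Q$, with uniform dependence of the bounds.

\begin{lemma}\label{l:deep}
There is $C_1$ such that, for all $T\ge1$ and $\delta>0$, there is $T'>T$
with the following property. Let $c$ be admissible, let $Q=Q(c(a),c(b))$, and
suppose that $[t-T',t+T']\subset[a,b]$. Then the set
$P=\pi_Q^{-1}[t-T,t+T)$ satisfies
\[
\Vol(P)\le v_c(t-T,t+T)+C_1,
\qquad \sup_PG_Q\le\eta_0(R)+\delta .
\]
\end{lemma}

\begin{proof}
Consider any sequence $(c_i,a_i,b_i,t_i)$ with $t_i-a_i\to\infty$ and
$b_i-t_i\to\infty$. It suffices to prove both inequalities along a
subsequence, with a constant $C_1$ that depends only on $g$ and $R$. After a
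shift of time and a change of marking, $t_i=0$ and the points $c_i(0)$ lie in
a compact set.

Let $\rho_i$ and $\sigma_i$ be the holonomy representations of $N_{c_i}$ and
$Q_i$. We conjugate them so that a base point of the model over $t=0$ is sent
to a fixed point $o\in H^3$. By \eqref{e:proper}, a subsequence converges
algebraically, say $\rho_i\to\rho$ and $\sigma_i\to\sigma$. Again by
\eqref{e:proper}, the elements that move $o$ by at most a given distance lie
in a finite set independent of $i$. So the limits are discrete and faithful,
and the convergence is also geometric.

The manifold $N=\rho(\pi_1(S))\backslash H^3$ is non-compact and has systole
at least $R$. By the model, the injectivity radius of $N_{c_i}$ is uniformly
bounded above at every point. The same then holds for $N$, so the limit set
of $\rho$ is the whole sphere.

The models of $N_{c_i}$ and of $Q_i$ agree on larger and larger balls about
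the base point. Composing the two model maps, we obtain uniform
quasi-isometric embeddings $\Psi_i$ of larger and larger balls about $o$ into
$H^3$. They intertwine $\rho_i$ and $\sigma_i$ up to bounded error. In the
limit we get a quasi-isometric embedding $\Psi:H^3\to H^3$ which intertwines
$\rho$ and $\sigma$ up to bounded error. Its boundary map is a quasiconformal
conjugacy. By Sullivan's theorem, it is induced by an isometry of $H^3$. The
distance between $\Psi$ and this isometry is bounded in terms of the
quasi-isometry constants.

Thus $Q_i$ also converges geometrically to $N$. For large $i$, the set $P_i$
embeds almost isometrically in $\pi_{c_i}^{-1}[-T-C,T+C)$, where $C$ does not
depend on $T$. With \eqref{e:linear} this gives the first inequality.

For the second, note that $\sys(Q_i)\ge1/K_0$. By Lemma \ref{l:heat}, the
tails of the series $G_{Q_i}$ are uniformly small. Hence $G_{Q_i}\to G_N$
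uniformly on sets at bounded distance from the base point. Lemma
\ref{l:heat}, applied to $N$, gives $G_N\le\eta_0(R)$.
\end{proof}

\begin{proposition}\label{p:E}
For every $\delta>0$ there is $C$ such that, for all admissible $c$ and all
$a\le b$,
\[
E(c(a),c(b))\le\Big(\frac{13}{3\pi}+\eta(R)+\delta\Big)\,v_c(a,b)+C .
\]
\end{proposition}

\begin{proof}
If $b-a\le1$, the pair $(c(a),c(b))$ lies in a compact set modulo $\Mod$, so
$E$ is bounded. Assume $b-a>1$. Choose $T$ and $\delta'$, and take the
corresponding $T'$ from Lemma \ref{l:deep}. Divide $[a,b]$ into half-open
intervals of length $2T$ to which the lemma applies, and at most two end
intervals of length at most $2T'+2T$. The part of $Q^1$ over the end
intervals has bounded volume, and $G_Q\le\eta_0(1/K_0)$ on it. Summing over
the intervals gives
\[
\Vol(Q^1)\le v_c(a,b)+C_1\frac{b-a}{2T}+C',
\qquad
\int_{Q^1}G_Q\le(\eta_0(R)+\delta')\Vol(Q^1)+C',
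\]
where $C'$ depends on $T$ and $\delta'$. By \cite{Sch} and Lemma
\ref{l:unfold},
\[
E(c(a),c(b))\le\frac{13}{3\pi}\Vol(Q^1)+2A\int_{Q^1}G_Q+C .
\]
By \eqref{e:linear}, $b-a\le Cv_c(a,b)+C$. The result follows on taking $T$
large and $\delta'$ small.
\end{proof}

We now restate this in terms of mapping classes. Fix a hyperbolic metric
$X_0$ on $S$. For a compact set $B\subset\T$, put
\[
w_B(\psi)=\sup_{X,Y\in B}e^{-E(X,\psi Y)} .
\]

\begin{proposition}\label{p:weight}
For every $K$ there is a compact set $B\subset\T$ such that, for every
$\delta>0$, the following holds with some constant $C_2$. Let $N$ be doubly
degenerate with $\sys(N)\ge R$. Let $e,e':X_0\to N$ be disjoint $K$-Lipschitz
$C^1$ embeddings which are homotopy equivalences, with $e'\simeq e\circ\psi$
and $\psi\in\Mod$. If $v$ is the volume of the region between them, then
\[
w_B(\psi)\ge\exp\Big(-\Big(\frac{13}{3\pi}+\eta(R)+\delta\Big)v-C_2\Big).
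\]
\end{proposition}

\begin{proof}
Mark $N$ by $e$. By Theorem \ref{t:model}, $N=N_c$ for an admissible line
$c$. The images of $e$ and $e'$ have bounded diameter, so $\pi_c$ is within a
bounded distance of constants $s$ and $t$ on them.

A fixed generating set of $\pi_1(S)$ has bounded displacement at a lift of a
point of $e(S)$. By \eqref{e:proper}, $c(s)$ lies in a compact set $B$ which
depends only on $g$, $R$ and $K$. The same argument, applied to $e'$, shows
that $c(t)\in\psi B$. Therefore $w_B(\psi)\ge e^{-E(c(s),c(t))}$.

Since $E$ is symmetric, we may assume $s\le t$. For a suitable $C$, a point
with $\pi_c>s+C$ can be joined to the end $\pi_c\to+\infty$ without meeting
$e(S)$. Likewise, a point with $\pi_c<t-C$ can be joined to the other end
without meeting $e'(S)$. So the region between the two surfaces contains all
points with $s+C<\pi_c<t-C$. By \eqref{e:linear}, $v_c(s,t)\le v+C'$. Now
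apply Proposition \ref{p:E}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Fix $k$, $R$ and $\delta>0$, and put $h=\frac{13}{3\pi}+\eta(R)+\delta$. Let
$n$ and $g_0$ be as in Theorem \ref{t:BS}. Fix a metric $X_0$ in each genus
$2\le g\le g_0$.

\subsection{Levels}

A \emph{$K$-level} in a product region $U\subset M$ is a smooth embedding
$e:X_0\times[-1,1]\to U$ which is a homotopy equivalence, is $K$-bilipschitz
for the distance of $M$, and has second derivatives bounded by $K$. We also
write $e$ for the parametrized surface $e|_{S\times\{0\}}$. Along a
geometrically convergent sequence, $K$-levels at bounded distance from the
base points subconverge in $C^1$ to an embedding.

There are $K$ and $D_0$ such that every point $p\in U$ with
$d(p,\partial U)\ge D_0$ lies within distance $K$ of a $K$-level. Otherwise
we could apply Theorem \ref{t:BS} iii) to a sequence of counterexamples with
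$K,D_0\to\infty$, and transport a collar of $S\times\{0\}$ from the limit.
After enlarging $K$, we may prescribe the orientation of the surface.

For each genus take $B$ from Proposition \ref{p:weight}, applied with the
Lipschitz constant $K$, and write $w=w_B$. Let $C_2\ge0$ be a constant valid
for all these genera. By Theorem \ref{t:sum},
\[
Z:=1+\sum_{g=2}^{g_0}\ \sum_{\psi\in\Mod}w(\psi)<\infty .
\]

\begin{lemma}\label{l:block}
For every $L$ there is $D\ge D_0+2L$ with the following property. Let
$p\in U$ satisfy $d(p,\partial U)\ge D$. Let $e,e'$ be $K$-levels contained in
$B(p,2L)$, at distance at least $1$ from each other, with
$e'\simeq e\circ\psi$ in $U$ and $\psi\in\Mod$. If $v$ is the volume of the
region of $U$ between them, then
\[
w(\psi)\ge\exp\big(-h(v+1)-C_2\big).
\]
\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $D\to\infty$. By Theorem
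\ref{t:BS}, we may assume that the genus is constant and that the manifolds
converge to a doubly degenerate manifold $N$. It satisfies $\sys(N)\ge R$.
The levels subconverge to disjoint $K$-Lipschitz embeddings
$e_\infty,e'_\infty$ of $X_0$ in $N$.

Choose a compact set $S\times[-r,r]\subset N$ containing both in its
interior. For large $i$ it embeds almost isometrically in $U_i$, by a
homotopy equivalence. Hence $e_\infty$ and $e'_\infty$ are homotopy
equivalences, $e'_\infty\simeq e_\infty\circ\psi_i$ for large $i$, and $v_i$
converges to the volume between $e_\infty$ and $e'_\infty$. This contradicts
Proposition \ref{p:weight}.
\end{proof}

The constants $Z$ and $C_2$ do not depend on $L$.

\subsection{Cutting the manifold}

Choose $K_1$ so that a $K$-level within distance $K$ of a point is contained
in the $K_1$-ball about that point. Let $L\ge4K_1+8$, and take $D$ from Lemma
\ref{l:block}.

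Let $U$ be a product region of $M\in\mathcal{M}(k,R)$, with boundary
components $\partial_\pm U$. Let $\sigma:[0,l]\to U$ be a shortest path from
$\partial_-U$ to $\partial_+U$, of unit speed. The distances in $U$ from
$\sigma(t)$ to $\partial_-U$ and $\partial_+U$ are $t$ and $l-t$. Call $U$
\emph{long} if $l\ge2D+L$.

For long $U$, put $t_j=D+jL$ for $0\le j\le m_U$, where $m_U\ge1$ is the
largest integer with $t_{m_U}\le l-D$. Choose $K$-levels $e_j$ within
distance $K$ of $\sigma(t_j)$, all with the same orientation. Define
$\psi_j\in\Mod$ by $e_j\simeq e_{j-1}\circ\psi_j$.

On $e_j$, the distance to $\partial_-U$ differs from $t_j$ by at most $K_1$.
So the levels are at distance at least $1$ from one another, and they occur
in order. They bound products $P_1,\ldots,P_{m_U}$ with disjoint interiors,
which we call \emph{blocks}. The block $P_j$ contains the ball of radius
$\frac12\min(R,1)$ about $\sigma(t)$ whenever
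$t_{j-1}+K_1+1\le t\le t_j-K_1-1$. For integer values of $t$ these balls are
disjoint and embedded. With Lemma \ref{l:block} we obtain
\begin{equation}\label{e:block}
\Vol(P_j)\ge c_0L,\qquad
w(\psi_j)\ge\exp\big(-h(\Vol(P_j)+1)-C_2\big),
\end{equation}
where $c_0>0$ depends only on $R$.

Let $M'$ be obtained from $M$ by removing, from each long region, the open
part between $e_0$ and $e_{m_U}$. It has at most $n+1$ components, and its
boundary components are parametrized and paired.

\begin{lemma}\label{l:finite}
For fixed $k$, $R$, $\delta$ and $L$, there are only finitely many
possibilities for $M'$, up to diffeomorphisms that respect the pairing, and
the boundary parametrizations up to isotopy.
\end{lemma}

\begin{proof}
Each level separates $U$, so it meets $\sigma$. Each component of $\partial U$
has diameter at most $b_0$. Hence every point of $U$ is within a bounded
distance of $\sigma$. It follows that a region which is not long has bounded
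diameter, and so do the two parts of a long region which remain in $M'$. By
Theorem \ref{t:BS} ii), each component of $M'$ has bounded diameter in $M$.

Given a sequence of such components, choose a base point in each. The ambient
manifolds have systole at least $R$, so they subconverge geometrically. The
boundary levels subconverge in $C^1$ to disjoint embeddings. Thus infinitely
many of the components are diffeomorphic, compatibly with the boundary
parametrizations up to isotopy. This proves finiteness for the components.
There are boundedly many components and boundedly many pairings.
\end{proof}

\subsection{The count}

The manifold $M$ is recovered from $M'$, up to homeomorphism, by gluing each
pair of boundary components with the mapping class $\psi_1\cdots\psi_{m_U}$.
By Mostow rigidity, $M$ is therefore determined up to isometry by
\begin{compactenum}[i)]
\item the manifold $M'$, with an ordering of its boundary pairs,
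\item the list $(\psi_1,\ldots,\psi_m)$ of the mapping classes of all the
blocks of $M$, and
\item the division of this list into at most $n$ consecutive parts.
\end{compactenum}

Suppose $\Vol(M)\le V$. The blocks have disjoint interiors, so
\eqref{e:block} gives
\[
m\le\frac{V}{c_0L},\qquad
\prod_{j=1}^m w(\psi_j)\ge\exp\big(-hV-(h+C_2)m\big).
\]
The sum of $\prod_jw(\psi_j)$ over all lists of length $m$ is at most $Z^m$.
Hence at most $Z^m\exp(hV+(h+C_2)m)$ lists of length $m$ can occur. By Lemma
\ref{l:finite},
\[
\#\{M\in\mathcal{M}(k,R)\ |\ \Vol(M)\le V\}
\le C\,e^{hV}\sum_{0\le m\le V/(c_0L)}(m+1)^n\big(Ze^{h+C_2}\big)^m ,
\]
where $C$ does not depend on $V$. Therefore
\[
h(k,R)\le h+\frac{\log Z+h+C_2}{c_0L}.
\]
Letting first $L\to\infty$ and then $\delta\to0$, we obtain
$h(k,R)\le\frac{13}{3\pi}+\eta(R)$. This proves Theorem \ref{t:main}. \qed

\end{document}
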